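\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Values of forms in short intervals]{Sums of powers and values of forms in short intervals over a fixed finite field}
\author{Claude}
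\date{Autonomous unpublished manuscript}

\begin{abstract}
Every interval $[x,x+x^\epsilon]$ with $x$ large is expected to contain a sum of two squares, and more generally a sum of $k$ positive $k$-th powers. For a form of degree $k$ in $s\le k$ variables the expected exponent is $1-s/k+\epsilon$.

We prove the analogue in $\FF_q[T]$ for every nonsingular form and for intervals around polynomials of degree divisible by $k$. The field is fixed, of characteristic large in terms of $k$ and $\epsilon$, and may be a prime field. Outside a small set of exceptional leading coefficients, which cannot be avoided, we count the representations in every interval, of any length, with an error of essentially square-root size.

The main step bounds the singular locus of the space of polynomial curves that have high contact with a hypersurface at a general point. In it, B\'ezout's inequality controls both the inseparability of a family of curves and the degree of the variety that it sweeps out.
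\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a positive form of degree $k$ in $s$ variables, where $2\le s\le k$. About $x^{s/k}$ integer vectors give a value of $F$ below $x$. If these values are evenly spread, then for large $x$ every interval
\begin{equation}\label{eq:conj}
[x,\;x+x^{1-s/k+\epsilon}]
\end{equation}
contains one of them. The subject of this paper is the analogous statement for polynomials over a finite field.

\subsection{Sums of Two Squares}
For $F=x_1^2+x_2^2$, Landau \cite{Landau} showed that the values have density $K/\sqrt{\log x}$. The same density is conjectured in all intervals of length $x^\epsilon$; see \cite{BBF} for the history. Even the existence of one value in each such interval is open. The best exponent known is $1/4$, due to Bambah and Chowla \cite{BC}. It is obtained by subtracting the largest possible square twice.

\subsection{Sums of Higher Powers}
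For $F=x_1^k+\dots+x_s^k$ the same greedy procedure gives the exponent $(1-1/k)^s$. This is $4/9$ for two cubes and $8/27$ for three cubes, whereas \eqref{eq:conj} predicts $1/3$ and $0$. Smaller exponents are known for almost all intervals, by work of Daniel \cite{Daniel}, Br\"udern and Wooley \cite{BW}, and Ghidelli \cite{Ghidelli}. For all intervals the greedy exponent has, to our knowledge, not been improved. Square-root cancellation in the relevant Weyl sums would by itself give only the larger exponent $1-s/(2k)$.

\subsection{Short Intervals in Function Fields}
Let $\FF_q$ be a finite field of characteristic $p$, and put $\|f\|=q^{\deg f}$ for $f\in\FF_q[T]$. A short interval is a set $\{f:\deg(f-f_0)<h\}$. It has $q^h$ elements, and for $h=0$ it is $\{f_0\}$.

Bank, Bary-Soroker, and Fehm \cite{BBF} found the density of the polynomials $A^2+TB^2$ in short intervals when the degree is fixed and $q\to\infty$. The closer analogue of \eqref{eq:conj} has $q$ fixed and the degree growing. In that setting Sawin \cite{SawinShort} proved nearly square-root cancellation for the divisor functions, that is, for the forms $x_1\cdots x_k$, when $p$ is large. Both works rest on the factorization of polynomials, which is not available for a general form.

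For other forms, the circle method gives the asymptotic formula in Waring's problem over large fixed fields with more than $2k$ variables, by work of Sawin \cite{SawinWaring} and Hase-Liu \cite{HL}. Browning, Glas, and Wang \cite{BGW} showed that sums of three cubes have positive density, assuming a case of the Ratios Conjecture. We know of no earlier result that reaches \eqref{eq:conj} for a nonsingular form of degree $k\ge3$.

\subsection{Values of Forms in Short Intervals in $\FF_q[T]$}
Throughout, $2\le s\le k$ and $p>k$. A form $F\in\FF_q[x_1,\dots,x_s]$ of degree $k$ is \emph{nonsingular} if $\nabla F$ has no zero in $\overline{\FF}_q^{\,s}\smallsetminus\{0\}$.

Let $a\in\FF_q^s$ satisfy $F(a)=c\neq0$, let $f_0\in\FF_q[T]$ have leading term $cT^{kd}$, and let $0\le h\le kd$. We count the representations with vector of leading coefficients $a$:
\[
R_a(f_0,h)=\#\big\{x\in\FF_q[T]^s:\ \deg(x_i-a_iT^d)<d\ \text{ for all }i,\quad \deg(F(x)-f_0)<h\big\}.
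\]
There are $q^{sd}$ vectors $x$ and $q^{kd}$ possible values, so the expected count is
\[
M=q^{\,h-(k-s)d}.
\]

\begin{theorem}\label{thm:main}
For $k\ge2$ and $\epsilon>0$ there is a constant $C=C(k,\epsilon)$ with the following property. Let $p>C$, let $F$ be a nonsingular form of degree $k$ in $s$ variables over $\FF_q$, where $2\le s\le k$, and let $c\in\FF_q^\times$. Then for all but at most $Cq^{s-2}$ of the $a\in\FF_q^s$ with $F(a)=c$ we have
\begin{equation}\label{eq:main}
\big|R_a(f_0,h)-M\big|\;\le\; q^{\epsilon d}\big(1+M^{1/2}\big)
\end{equation}
for all $d\ge C$, all $f_0$ with leading term $cT^{kd}$, and all $0\le h\le kd$.
\end{theorem}

The equation $F(a)=c$ has about $q^{s-1}$ solutions, so the exceptional $a$ form a proportion $O_{k,\epsilon}(1/q)$. They do not depend on $d$, $f_0$ or $h$. At $h=0$ the theorem gives $R_a(f_0,0)\le3q^{\epsilon d}$, which is Hardy and Littlewood's Hypothesis~K away from the exceptional directions. For larger $h$ it gives the analogue of \eqref{eq:conj}.

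\begin{corollary}\label{cor:gaps}
Let $F$ be as above, and let $p$ and $d$ be large in terms of $k$ and $\epsilon$. For every $f_0$ of degree $kd$ and every $h$ with $(k-s+\epsilon)d\le h\le kd$, the interval $\deg(f-f_0)<h$ contains at least $Mq^{-\epsilon d}$ distinct values $F(x)$ with $\deg x_i\le d$.

In particular, there is such a value with $\|F(x)-f_0\|\le\|f_0\|^{1-s/k+\epsilon}$, and there is a sum of $k$ $k$-th powers of polynomials of degree at most $d$ within distance $\|f_0\|^{\epsilon}$ of $f_0$.
\end{corollary}

The exponent $1-s/k$ is optimal. Indeed, for $h\le(k-s)d-s$ there are more intervals than vectors $x$.

In the regime of \cite{BBF}, where the degree is fixed, the factor $q^{\epsilon d}$ is not needed.

\begin{theorem}\label{thm:largeq}
For $k\geq2$ and $d\ge1$ there is a constant $C=C(k,d)$ with the following property. If $p>C$ and $F$ and $c$ are as above, then for all but at most $Cq^{s-2}$ of the $a$ with $F(a)=c$ we have
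\[
\big|R_a(f_0,h)-M\big|\le C\,(qM)^{1/2}
\]
for all $f_0$ with leading term $cT^{kd}$ and all $(k-s)d+2\le h\le kd$.
\end{theorem}

Thus, for $p$ large in terms of $k$ and $d$, every polynomial of degree $kd$ becomes a sum of $k$ $k$-th powers of polynomials of degree at most $d$ after its last two coefficients are suitably changed.

These results have the following limits. We count representations, and obtain the number of distinct values only up to a factor $q^{\epsilon d}$, so we do not prove Landau's asymptotic for fixed $q$. The coefficients of $F$ are constants, which excludes $A^2+TB^2$. The degree of $f_0$ is divisible by $k$, and the constants $C$ are not made explicit. On the other hand, both the exceptional set and a condition on the characteristic are necessary in Theorem~\ref{thm:main}, as Section~\ref{sec:exceptions} shows.

\subsection{Methods}
The number $R_a(f_0,h)$ counts the points of a variety that degenerates to a weighted cone $Z$, independent of $f_0$. The points of $Z$ are the polynomial curves through $a$ with a prescribed order of contact with the hypersurface $Y=\{F=c\}$. In Section~\ref{sec:count} we reduce the count to a bound for the dimension of the singular locus of $Z$. This part follows the strategy of Hooley and Katz \cite{HK}, which was applied to short intervals by Hast and Matei \cite{HM} and by Sawin \cite{SawinShort}.

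The bound for the singular locus is the new part. A singular point of $Z$ is a curve that is not free, in a logarithmic sense. In characteristic zero, a rational curve through a very general point is free \cite[II.3.11]{Kollar}. That principle fails here for two reasons: families of curves of degree $d\gg p$ can be inseparable, and as $d$ varies the special points could exhaust $Y(\FF_q)$.

In Section~\ref{sec:span} we overcome both with one observation. A component of the singular locus has degree at most exponential in $d$. If we evaluate its curves at $\eta d$ points, any inseparability, and the degree of the variety swept out, each contribute a factor at every point. So for large $p$, after a small loss of dimension, the curves separably sweep out a variety of degree bounded independently of $d$. In Section~\ref{sec:general} we apply the characteristic zero argument to these bounded varieties.

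Excluding inseparability by a degree bound is a known device for curves of bounded degree; see \cite{STZ}. In characteristic zero, large families of non-free curves were traced to bounded families of varieties by Lehmann, Riedl, and Tanimoto \cite{LRT}, using foliations. See \cite{LT} for the difficulties in characteristic $p$.

\section{The cone of approximate solutions}\label{sec:cone}
Fix an uncountable algebraically closed field $\KK\supseteq\FF_q$. Varieties are over $\KK$ unless we say otherwise.

The degree of an affine algebraic set is the sum of the degrees of its irreducible components. We use the following standard facts; see \cite{Heintz}.
\begin{enumerate}[(D1)]
\item $\deg(V\cap V')\le\deg V\cdot\deg V'$ and $\deg(V\times V')=\deg V\cdot\deg V'$.
\item The closure of the image of $V$ under an affine linear map has degree at most $\deg V$.
\item An irreducible $V$ is the zero set of polynomials of degree at most $\deg V$.
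\end{enumerate}
Slicing by coordinate hyperplanes and using (D1), one sees that $V$ has at most $(\deg V)\,q^{\dim V}$ points with coordinates in $\FF_q$.

\begin{lemma}\label{lem:insep}
Let $W$ be an irreducible affine variety and $\pi$ an affine linear map. Let $\delta=\dim\overline{\pi(W)}$, and let $\rho$ be the generic rank of the differential of $\pi|_W$. Then $p^{\delta-\rho}\le\deg W$.
\end{lemma}

\begin{proof}
Let $L=\KK(W)$ and $w=\dim W$. Choose a transcendence basis $z_1,\dots,z_w$ of $L$ consisting of affine linear functions, the first $\delta$ of which are coordinates of $\pi$.

Suppose that $b_1,\dots,b_n$ are polynomials of degree at most $N_0$ on $W$ that are linearly independent over $\KK(z)$. The products $b_iz^\alpha$ with $|\alpha|\le N-N_0$ are then linearly independent over $\KK$ and have degree at most $N$. Comparing with the Hilbert function of $W$ as $N\to\infty$ gives $n\le\deg W$. Hence $[L:\KK(z)]\le\deg W$.

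The $dz_i$ span a subspace of dimension at most $\rho+w-\delta$ in the $w$-dimensional space $\Omega_{L/\KK}$. So $\Omega_{L/\KK(z)}$ has dimension $n'\ge\delta-\rho$, and $p^{n'}=[L:L^p(z)]\le[L:\KK(z)]$.
\end{proof}

Dividing $F$ and $f_0$ by $c$, we assume until Section~\ref{sec:exceptions} that $c=1$. Let $Y=\{F=1\}\subseteq\Aff^s$. Its closure $\overline Y\subseteq\PP^s$ is a smooth hypersurface of positive dimension, so $Y$ is irreducible.

Fix $a\in Y$, $d\ge1$ and $0\le m\le kd$, and let
\[
\mathcal A=\{y\in\KK[t]^s:\ \deg y\le d,\ y(0)=a\}\cong\Aff^{sd},
\]
where $\deg y=\max_i\deg y_i$. We call the points of $\mathcal A$ \emph{curves}, and we write $\ev_\tau$ for the affine linear map $y\mapsto y(\tau)$.

The multiplicative group acts on $\mathcal A$ by $y(t)\mapsto y(\lambda t)$, which gives the coefficient of $t^j$ the weight $j$. A closed set that is stable under an action with positive weights is called a \emph{cone}. Each irreducible component of a cone is a cone and contains the vertex. In $\mathcal A$ the vertex is the constant curve $a$.

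\begin{definition}
Let $Z\subseteq\mathcal A$ be the subscheme defined by the $m$ equations
\[
F(y(t))\equiv1\pmod{t^{m+1}},
\]
and let $S\subseteq Z$ be the set where their Jacobian matrix has rank less than $m$.
\end{definition}

Both $Z$ and $S$ are cones.

\begin{lemma}\label{lem:degS}
Every irreducible component of $S$ has degree at most $k^{2kd}$.
\end{lemma}

\begin{proof}
Let $J(y)$ be the Jacobian matrix. The set $\{(y,\alpha)\in Z\times\Aff^m:\alpha J(y)=0\}$ is defined by $m+sd\le2kd$ equations of degree at most $k$. The set $S$ is the union of the closures of the projections of those of its components on which $\alpha$ does not vanish identically. Apply (D1) and (D2).
\end{proof}

\begin{lemma}\label{lem:free}
Let $L\supseteq\KK$ be a field and $y\in Z(L)$. Suppose that the vectors $v\in L[t]^s$ with
\[
\deg v\le d,\qquad\nabla F(y)\cdot v\equiv0\pmod{t^m}
\]
span $L(t)^s$ over $L(t)$. Then $y\notin S(L)$.
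\end{lemma}

\begin{proof}
On $\PP^1_L$, identify the sections of $\cO(j)$ with the polynomials of degree at most $j$. As $\nabla F(a)\ne0$, the vector $\nabla F(y)$ defines a surjection of sheaves $\cO(d)^s\to\cO/t^m$. Let $E$ be its kernel.

By assumption the global sections of $E$ span its generic fibre. So $E$ is a sum of line bundles of nonnegative degree, and $H^1(E(-1))=0$. Thus $w\mapsto\nabla F(y)\cdot w$ maps the vectors of degree at most $d-1$ onto $L[t]/t^m$. Multiplied by $t$, this map is the Jacobian at $y$.
\end{proof}

\section{Connection with point counts}\label{sec:count}
For a variety $V$ over $\FF_q$, let $b(V)$ be the total dimension of $H^*_c(V_{\overline{\FF}_q},\Ql)$, where $\ell\ne p$. Katz \cite[Theorem~12]{Katz} proved that if $V\subseteq\Aff^N$ is defined by $r$ equations of degree at most $k$, then
\begin{equation}\label{eq:katz}
b(V)\le3(k+2)^{N+r}.
\end{equation}
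We need a weighted form of the estimate of Hooley and Katz \cite{HK}.

\begin{lemma}\label{lem:HK}
Give positive weights to the coordinates of $\Aff^N$. Let $V\subseteq\Aff^N$ be defined over $\FF_q$ by $N-D$ weighted homogeneous polynomials of positive weight. Suppose that the locus $\Sigma\subseteq V$ where their Jacobian has rank less than $N-D$ has dimension at most $\sigma$, where $0\le\sigma\le D-2$. Then
\[
\big|\#V(\FF_q)-q^D\big|\le b(V)\,q^{(D+\sigma+1)/2}.
\]
\end{lemma}

\begin{proof}
All cohomology is taken over $\overline{\FF}_q$. Each component of $V$ has dimension at least $D$, so none lies in $\Sigma$. Hence $V$ is a complete intersection of pure dimension $D$, and $\mathcal F=\Ql[D]$ is perverse \cite[Lemma~III.6.5]{KW}.

The trace map gives a morphism from $\mathcal F$ to its twisted Verdier dual $(\mathbb D\mathcal F)(-D)$, which is an isomorphism off $\Sigma$. Its mapping cone is supported on $\Sigma$ and lies in perverse degrees $-1$ and $0$. Therefore the mapping cone has no cohomology in degrees below $-\sigma-1$. By duality we obtain
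\[
H^{2D-i}(V,\Ql)\cong H^i_c(V,\Ql)^\vee(-D)\qquad\text{for } i>D+\sigma+1.
\]
The action of the multiplicative group extends to a morphism $\Aff^1\times V\to V$, which is a homotopy from a constant map to the identity. So $V$ has the cohomology of a point. It follows that $H_c^{2D}(V,\Ql)=\Ql(-D)$ and that $H_c^i(V,\Ql)=0$ for $D+\sigma+1<i<2D$. The trace formula and Deligne's bound for the weights \cite{Deligne} give the claim.
\end{proof}

\begin{proposition}\label{prop:count}
Let $a\in Y(\FF_q)$, let $f_0$ be monic of degree $kd$, and put $m=kd-h$ and $D=sd-m$, so that $M=q^D$. If $\dim S\le\sigma$, where $0\le\sigma\le D-2$, then
\[
\big|R_a(f_0,h)-q^D\big|\le21\,(k+2)^{2kd}\,q^{(D+\sigma+1)/2}.
\]
\end{proposition}

\begin{proof}
Put $y(t)=t^dx(1/t)$ and $g(t)=t^{kd}f_0(1/t)$. Then $R_a(f_0,h)=\#X(\FF_q)$, where $X\subseteq\mathcal A$ is defined by $F(y(t))\equiv g(t)\pmod{t^{m+1}}$.

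Let $\cX\subseteq\mathcal A\times\Aff^1$ be defined by
\[
F(y(t))\equiv g(\lambda t)\pmod{t^{m+1}}.
\]
It is a cone if $\lambda$ has weight $1$. Its fibre over $\lambda=0$ is $Z$, and the complement of this fibre is isomorphic to $X\times\mathbb G_m$. Hence
\begin{equation}\label{eq:split}
\#\cX(\FF_q)=\#Z(\FF_q)+(q-1)\,\#X(\FF_q),\qquad b(\cX)\le b(Z)+2b(X).
\end{equation}

The locus in $\cX$ where the Jacobian with respect to $y$ has rank less than $m$ is a cone that meets $\lambda=0$ in $S$. Each of its components contains the vertex, so its dimension is at most $\sigma+1$. Thus Lemma~\ref{lem:HK} applies to $Z$ with $(D,\sigma)$ and to $\cX$ with $(D+1,\sigma+1)$.

By \eqref{eq:katz}, both $b(Z)$ and $b(X)$ are at most $\beta=3(k+2)^{2kd}$. Now \eqref{eq:split} gives
\[
(q-1)\,\big|\#X(\FF_q)-q^D\big|\le(3q+1)\,\beta\,q^{(D+\sigma+1)/2},
\]
and $3q+1\le7(q-1)$.
\end{proof}

\section{Spanning families of curves}\label{sec:span}
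Let $W\subseteq\mathcal A$ be an irreducible closed set, with function field $L$ and generic curve $y\in L[t]^s$. We extend each $\KK$-derivation $\partial$ of $L$ to $L(t)$ by $\partial t=0$.

\begin{definition}
The \emph{rank} $\rk W$ is the dimension over $L(t)$ of the span of the vectors $\partial y$. We say that $W$ \emph{lies on} an irreducible variety $V\subseteq\Aff^s$ if all its curves have image in $V$. We say that $W$ \emph{spans} $V$ if moreover $\rk W=\dim V$.
\end{definition}

For every $\tau\in\KK$, the differential of $\ev_\tau|_W$ has generic rank at most $\rk W$. Also, $\rk W$ is at most the transcendence degree of $\KK(y_1,\dots,y_s)\subseteq L(t)$ over $\KK$. So if $W$ lies on $V$, then $\rk W\le\dim V$. If $W$ spans $V$, then $y\colon\operatorname{Spec}L(t)\to V$ is dominant.

\begin{lemma}\label{lem:descent}
Let $W\subseteq\mathcal A$ be an irreducible cone that lies on $V$ but does not span $V$. Let $e$ and $n$ be positive integers with $\deg W\le e^n$ and $p>e$. Then there is a polynomial $G\in\KK[x_1,\dots,x_s]$ of degree at most $e$, not identically zero on $V$, such that
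\[
\dim\{z\in W:\ G(z(t))=0\text{ in }\KK[t]\}\ \ge\ \dim W-s^2n.
\]
\end{lemma}

\begin{proof}
Let $r=\dim V$, and let $K_0\subseteq\KK$ be a countable algebraically closed field over which $W$ and $V$ are defined. Choose $y\in W(\KK)$ generic over $K_0$. Choose $t_1,t_2,\ldots\in\KK$ algebraically independent over $K_0(y)$, and put $K_1=K_0(t_1,t_2,\dots)$.

Let $\delta_j$ be the transcendence degree of $y(t_1),\dots,y(t_j)$ over $K_1$. This is the dimension of the image of $W$ under $(\ev_{t_1},\dots,\ev_{t_j})$. Put $r_j=\delta_{j+1}-\delta_j$. By symmetry in the $t_i$, the number $r_j$ is the transcendence degree of $y(t_i)$ over $K_1(y(t_1),\dots,y(t_j))$ for every $i>j$. Hence $r\ge r_0\ge r_1\ge\cdots$.

\medskip\noindent
\emph{Claim 1: There is $j\le sn$ with $r_j=r_{j+n}<r$.}

Since $\rk W\le r-1$, the differential of $(\ev_{t_1},\dots,\ev_{t_n})$ on $W$ has generic rank at most $n(r-1)$. Lemma~\ref{lem:insep} gives
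\[
p^{\,\delta_n-n(r-1)}\le e^n<p^n.
\]
So $\delta_n<nr$, and therefore $r_n\le r_{n-1}<r$. The $s+1$ numbers $r_n,r_{2n},\dots,r_{(s+1)n}$ are nonincreasing and lie in $\{0,\dots,s-1\}$. Two consecutive ones are equal, which proves the claim.

\medskip
Fix such a $j$. Let $K_2$ be the algebraic closure of $K_0(t_1,\dots,t_j,y(t_1),\dots,y(t_j))$, and let $W_1$ be the locus of $y$ over $K_2$. It is a component of a generic fibre of $(\ev_{t_1},\dots,\ev_{t_j})$ on $W$, hence of a linear section of $W$. Thus
\begin{equation}\label{eq:W1}
\deg W_1\le e^n,\qquad\dim W_1=\dim W-\delta_j\ge\dim W-s^2n.
\end{equation}

\medskip\noindent
\emph{Claim 2: There is $H\in K_2[t,x]$, of degree at most $e$ in $x$, such that $H(t,z(t))=0$ for all $z\in W_1$, and $H(0,x)$ is not identically zero on $V$.}

The $t_i$ with $i>j$ are algebraically independent over $K_2(y)$. So $y$ is still generic on $W_1$ over $K_2(t_{j+1},t_{j+2},\dots)$. It follows that $\Gamma_i=\overline{\ev_{t_i}(W_1)}$ is irreducible of dimension $r_j$ for each $i>j$.

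The image of $W_1$ under $(\ev_{t_{j+1}},\dots,\ev_{t_{j+n}})$ has dimension $r_j+\dots+r_{j+n-1}=nr_j$. It is therefore dense in $\Gamma_{j+1}\times\dots\times\Gamma_{j+n}$. By (D1), (D2) and \eqref{eq:W1},
\[
\deg\Gamma_{j+1}\cdots\deg\Gamma_{j+n}\le e^n.
\]
So some $\Gamma_i$ has degree at most $e$.

This $\Gamma_i$ is a proper subvariety of $V$. Its ideal is the kernel of a homomorphism defined over $K_2(t_i)$, so it is itself defined over $K_2(t_i)$. By (D3), some polynomial over $K_2(t_i)$ of degree at most $e$ vanishes on $\Gamma_i$ but not on $V$.

Modulo the ideal of $V$, write this polynomial as $\sum_\mu g_\mu(t_i)\,b_\mu(x)$, where the $b_\mu\in K_2[x]$ have degree at most $e$ and are linearly independent on $V$. After scaling, the $g_\mu$ are polynomials over $K_2$ that do not all vanish at $0$. Put $H=\sum_\mu g_\mu(t)\,b_\mu(x)$. As $t_i$ is transcendental over $K_2$, we have $H(t,z(t))=0$ for all $z\in W_1(K_2)$, and these points are dense in $W_1$. This proves the claim.

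\medskip\noindent
\emph{Conclusion of the proof.} The set
\[
\{(z,\lambda)\in W\times\Aff^1:\ H(\lambda t,z(t))=0\}
\]
is a cone, with $\lambda$ of weight $1$. It contains $W_1\times\{1\}$ and hence the orbit of this set, so its dimension is at least $\dim W_1+1$. Each of its components contains the vertex. So its intersection with $\lambda=0$ has dimension at least $\dim W_1$. By \eqref{eq:W1}, the polynomial $G=H(0,x)$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:span}
For $\eta>0$ there is $B=B(k,\eta)$ with the following property. Let $p>B$, and let $a$, $d$, $m$ be arbitrary with $S\ne\emptyset$. Then there are an irreducible variety $V\subseteq\Aff^s$ with $\deg V\le B$ and an irreducible cone $W\subseteq S$ that spans $V$, such that
\[
\dim W\ge\dim S-s^3(\eta d+1).
\]
\end{proposition}

\begin{proof}
Put $n=\lceil\eta d\rceil$. Define
\[
e_0=\lceil k^{2k/\eta}\rceil,\qquad e_{i+1}=\lceil e_i^{\,1+2e_i/\eta}\rceil,\qquad B=e_0e_1\cdots e_{k-1}.
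\]
Let $V_0=\Aff^s$, and let $W_0$ be a component of $S$ of maximal dimension. Lemma~\ref{lem:degS} gives $\deg W_0\le e_0^n$.

Suppose that $W_i$ lies on $V_i$ without spanning it, that $\dim V_i=s-i$, and that $\deg W_i\le e_i^n$. Lemma~\ref{lem:descent} provides a polynomial $G$ of degree at most $e_i$. The cone $\{z\in W_i:G(z(t))=0\}$ is cut out in $W_i$ by at most $e_id+1\le2e_id$ equations of degree at most $e_i$. By (D1) its degree is at most $e_{i+1}^n$.

Let $W_{i+1}$ be a component of this cone of maximal dimension, so that $\dim W_{i+1}\ge\dim W_i-s^2n$. Since $W_{i+1}\times\Aff^1$ is irreducible, $W_{i+1}$ lies on a single component $V_{i+1}$ of $V_i\cap\{G=0\}$. This component has dimension $s-i-1$ and degree at most $e_i\deg V_i$.

A family that lies on a point spans it, so the process stops after at most $s$ steps.
\end{proof}

\section{The general base point}\label{sec:general}
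We now show that a positive-dimensional subset of $S$ cannot span a variety that moves in a sufficiently large family. We then show that all varieties of bounded degree through a general point of $Y$ move in this way.

Let $H_\infty\subseteq\PP^s$ be the hyperplane at infinity. To an irreducible variety $V\subseteq\Aff^s$ we attach the pair
\[
(P,\partial P)=\begin{cases}(\PP^s,\ \overline Y\cup H_\infty),&V\not\subseteq Y,\\ (\overline Y,\ \overline Y\cap H_\infty),&V\subseteq Y.\end{cases}
\]

\begin{definition}
We call $V$ \emph{mobile} if there are a smooth variety $U$, a point $u\in U$, a smooth projective morphism $\cV\to U$ with connected fibres, a divisor $\cD\subseteq\cV$ with strict normal crossings relative to $U$, and a morphism $\phi\colon\cV\to P$, such that:
\begin{enumerate}[(a)]
\item $\phi$ maps the fibre $\widetilde V$ over $u$ birationally onto the closure of $V$;
\item $\phi^{-1}(\partial P)\subseteq\cD$ as sets;
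\item $\phi$ is smooth at the generic point of $\widetilde V$.
\end{enumerate}
The same definition applies over any algebraically closed field.
\end{definition}

\begin{proposition}\label{prop:mobile}
If an irreducible closed set $W\subseteq S$ spans a mobile variety $V$, then $\dim W=0$.
\end{proposition}

\begin{proof}
Let $L=\KK(W)$, let $y\in L[t]^s$ be the generic curve, and put $d'=\deg y$. If $d'=0$, then $W=\{a\}$, so assume $d'>0$. Since $y$ is dominant onto $V$, it lifts by (a) to a morphism $\tilde y\colon\PP^1_L\to\widetilde V$ that sends the generic point to the generic point.

Let $Q$ be $\widetilde V$ or $\cV$. A local section of $\tilde y^*T_Q$ is a $\KK$-derivation $\xi$ from functions on $Q$ to functions on $\PP^1_L$. Let $\cE_Q\subseteq\tilde y^*T_Q$ be the subsheaf of those $\xi$ that are logarithmic at $t=0$ and at $t=\infty$. This means that $\xi(g)/\tilde y^*g$ is regular at these points whenever $g$ is a local equation of a component of $\cD$.

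Thus $\cE_Q$ agrees with $\tilde y^*T_Q(-\log\cD)$ at $0$ and $\infty$, and with $\tilde y^*T_Q$ elsewhere. Since $\cV\to U$ is smooth and $\cD$ has relative normal crossings, there is an exact sequence of vector bundles
\begin{equation}\label{eq:ext}
0\to\cE_{\widetilde V}\to\cE_{\cV}\to\cO^{\dim U}\to0 .
\end{equation}

\medskip\noindent
\emph{Claim 1: $\cE_{\cV}$ is generated by its global sections.}

A $\KK$-derivation $\partial$ of $L$ preserves the local rings of $\PP^1_L$. So $g\mapsto\partial(\tilde y^*g)$ is a global section of $\tilde y^*T_{\widetilde V}$. It is logarithmic at $0$ and $\infty$, because there $\tilde y^*g$ is a power of $t$ times a unit, and $\partial t=0$.

As $W$ spans $V$, these sections span the generic fibre of $\cE_{\widetilde V}$. Hence $\cE_{\widetilde V}$ is a sum of line bundles of nonnegative degree. It is therefore globally generated with $H^1(\cE_{\widetilde V})=0$, and the claim follows from \eqref{eq:ext}.

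\medskip
For $\xi\in H^0(\cE_{\cV})$, let $v\in L(t)^s$ have coordinates $v_i=\xi(\phi^*x_i)$. By Claim~1 and (c), these vectors $v$ span the tangent space of $P$ at $y$ over $L(t)$.

Let $g$ be a local function on $P$ whose zero set lies in $\partial P$. By (b), $\phi^*g$ is locally a unit times a monomial in the local equations of $\cD$. Hence
\begin{equation}\label{eq:log}
\xi(\phi^*g)/g(y)\ \text{ is regular at $t=0$ and at $t=\infty$,}
\end{equation}
at whichever of these points $g$ is defined.

\medskip\noindent
\emph{Claim 2: Each $v$ is a polynomial vector of degree at most $d'$.}

The morphism $\phi\circ\tilde y$ maps $\Aff^1_L$ into $\Aff^s$, so $v\in L[t]^s$. Choose $i$ with $\deg y_i=d'$. At the image of $t=\infty$, the functions $x_j/x_i$ are regular and $1/x_i$ is an equation of $H_\infty$. So $\xi(\phi^*(x_j/x_i))$ is regular at $\infty$, and by \eqref{eq:log} so is $v_i/y_i$. The claim follows from
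\[
v_j=y_i\,\xi(\phi^*(x_j/x_i))+y_j\,v_i/y_i .
\]

\medskip\noindent
\emph{Conclusion of the proof.} Suppose first that $V\not\subseteq Y$. Then the $v$ span $L(t)^s$. By \eqref{eq:log} with $g=F-1$, the polynomial $\nabla F(y)\cdot v$ vanishes at $t=0$ at least to the order of $F(y)-1$, which is at least $m+1$. Lemma~\ref{lem:free} gives $y\notin S(L)$, contrary to $W\subseteq S$.

So $V\subseteq Y$, and $F(y)=1$. Hence $y$, viewed as a section of $\cO(d')^s$, has no zero. Since $F$ is nonsingular, $\nabla F(y)$ defines a surjection $\cO(d')^s\to\cO(kd')$. Its kernel $E$ has rank $s-1$ and degree $(s-k)d'\le0$.

The vectors $v$ are global sections of $E$ that span its generic fibre. So $E$ is a trivial bundle, and none of its nonzero sections has a zero. For every $\KK$-derivation $\partial$ of $L$, the vector $\partial y$ is a section of $E$. It vanishes at $t=0$, because $y(0)=a$. Hence $\partial y=0$. The coefficients of $y$ generate $L$, so $L$ has no nonzero $\KK$-derivation, and $\dim W=0$.
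\end{proof}

\begin{lemma}\label{lem:charzero}
Let $K_0\subseteq K$ be algebraically closed fields of characteristic zero, and let $F$ be a nonsingular form over $K_0$. If an irreducible variety $V\subseteq\Aff^s_K$ contains a point of $Y(K)$ that is generic over $K_0$, then $V$ is mobile.
\end{lemma}

\begin{proof}
By Hironaka's theorem \cite{Hironaka}, there is a birational morphism from a smooth projective variety $\widetilde V$ onto the closure of $V$ such that the preimage of $\partial P$ lies in a strict normal crossings divisor. These data are defined over a finitely generated extension of $K_0$ inside $K$.

Spread them out over a smooth $K_0$-variety $U$ with this function field, and shrink $U$. We get $\cV$, $\cD$ and $\phi$ over $K_0$ satisfying (a) and (b), where $u\in U(K)$ is generic over $K_0$.

The closure of $\phi(\cV)$ is an irreducible $K_0$-subvariety of $P$ that contains $V$. It therefore contains a generic point of $Y$, and so contains $\overline Y$. If $V\not\subseteq Y$, it is strictly larger than $\overline Y$ and hence equals $\PP^s$. Thus $\phi$ is dominant in both cases.

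In characteristic zero, $\phi$ is then smooth at the generic point of $\cV$. The generic point of $\widetilde V$ lies over that point, so (c) holds after extending scalars to $K$.
\end{proof}

\begin{proposition}\label{prop:general}
For every $B$ there is $B'=B'(k,B)$ with the following property. Let $F$ be a nonsingular form over an algebraically closed field of characteristic $p>B'$. Then there is a polynomial $\Delta$ of degree at most $B'$, not identically zero on $Y$, such that every irreducible variety $V$ of degree at most $B$ that contains a point $a\in Y$ with $\Delta(a)\ne0$ is mobile.
\end{proposition}

\begin{proof}
We may fix $s$. Suppose that the statement fails. Then for each $n$ there is a nonsingular form $F_n$ over an algebraically closed field $K_n$ of characteristic greater than $n$ with the following property. If $\Xi_n\subseteq Y_n(K_n)$ is the set of points that lie on some non-mobile irreducible variety of degree at most $B$, then every polynomial of degree at most $n$ that vanishes on $\Xi_n$ vanishes on $Y_n$.

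Let $K$ be a nonprincipal ultraproduct of the $K_n$. It is algebraically closed of characteristic zero, and the $F_n$ define a nonsingular form $F$ over $K$. Let $K_0\subseteq K$ be a countable algebraically closed field containing the coefficients of $F$.

A polynomial over $K_0$ that is not identically zero on $Y$ is not identically zero on the ultraproduct of the $\Xi_n$. There are countably many such polynomials, and they are closed under products. By the countable saturation of ultraproducts, there are $a_n\in\Xi_n$ whose limit $a\in Y(K)$ is a zero of none of them. So $a$ is generic over $K_0$.

Choose non-mobile irreducible varieties $V_n\ni a_n$ of degree at most $B$. By (D3), each is the zero set of $\binom{B+s}{s}$ polynomials of degree at most $B$. The limits of these polynomials define an algebraic set $V\ni a$. It is irreducible, since geometric irreducibility is a constructible condition on the coefficients. By Lemma~\ref{lem:charzero}, $V$ is mobile.

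The form $F$, the equations of $V$, and the data $U,u,\cV,\cD,\phi$ are all defined over a finitely generated subring $R\subseteq K$. After inverting one element of $R$, the conditions in the definition of mobility hold in every geometric fibre over $\operatorname{Spec}R$, by the usual spreading out \cite[\S\S8, 9, 17]{EGA}. As $R$ is finitely presented, the inclusion $R\subseteq K$ comes from homomorphisms $R\to K_n$ for almost all $n$. So $V_n$ is mobile for almost all $n$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
The last two sections combine to give the bound for the singular locus.

\begin{theorem}\label{thm:sing}
For $\eta>0$ there is $C_1=C_1(k,\eta)$ with the following property. If $p>C_1$, then for all but at most $C_1q^{s-2}$ points $a\in Y(\FF_q)$ we have
\[
\dim S\le s^3(\eta d+1)\qquad\text{for all }d\ge1\text{ and }0\le m\le kd.
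\]
\end{theorem}

\begin{proof}
Take $B$ from Proposition~\ref{prop:span}, and then $B'$ and $\Delta$ from Proposition~\ref{prop:general}. The set $Y\cap\{\Delta=0\}$ has dimension at most $s-2$ and degree at most $kB'$. So it contains at most $kB'q^{s-2}$ points of $\FF_q^s$.

Let $\Delta(a)\neq0$ and $S\ne\emptyset$, and let $V$ and $W$ be as in Proposition~\ref{prop:span}. The variety $V$ contains $a$, so it is mobile. Proposition~\ref{prop:mobile} gives $\dim W=0$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon\le1$. Apply Theorem~\ref{thm:sing} with $\eta=\epsilon/(4k^3)$, let $a$ be non-exceptional, and put $\sigma=\lfloor s^3(\eta d+1)\rfloor$. Choose $C\ge C_1$ so large that for $d\geq C$ and $q>C$ we have
\[
\sigma+2\le\epsilon d/2,\qquad22\,(k+2)^{2kd}\le q^{\epsilon d/2}.
\]
Write $M=q^D$. If $D\ge\sigma+2$, then \eqref{eq:main} follows at once from Proposition~\ref{prop:count}.

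If $D<\sigma+2$, put $h'=(k-s)d+\sigma+2$, so that $h<h'\le kd$. Proposition~\ref{prop:count} applied to $h'$ gives
\[
R_a(f_0,h)\le R_a(f_0,h')\le22\,(k+2)^{2kd}q^{\sigma+2}\le q^{\epsilon d}.
\]
Since also $M\le q^{\epsilon d}$, we get \eqref{eq:main} again.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
We may assume $\epsilon<1$. Let $c$ be the leading coefficient of $f_0$. The hypersurface $F=c$ is geometrically irreducible, so it has $q^{s-1}+O_k(q^{s-3/2})$ points over $\FF_q$ by \cite{LW}. For large $p$, one of these points $a$ is non-exceptional for Theorem~\ref{thm:main} with $\epsilon/4$ in place of $\epsilon$.

As $M\ge q^{\epsilon d}$, we get $R_a(f_0,h)\ge M/2$ for large $d$. Every $f$ in the interval has leading term $cT^{kd}$, so $R_a(f,0)\le3q^{\epsilon d/4}$. Dividing the first bound by the second gives the number of distinct values. For the remaining assertions take $h=\lceil(k-s+\epsilon)d\rceil$, and note that $x_1^k+\dots+x_k^k$ is nonsingular.
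\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:largeq}]
Put $B=k^{2kd}$, take $B'$ and $\Delta$ from Proposition~\ref{prop:general}, and let $p>\max(B,B')$ and $\Delta(a)\ne0$. Let $W$ be a component of $S$, and put $V=\overline{\ev_1(W)}$.

Since $W$ is a cone, it lies on $V$. By Lemma~\ref{lem:degS} and (D2), $\deg V\le\deg W\le B$. As $p>\deg W$, Lemma~\ref{lem:insep} shows that the differential of $\ev_1|_W$ has generic rank $\dim V$. So $W$ spans $V$.

The variety $V$ is mobile, so $\dim W=0$ by Proposition~\ref{prop:mobile}. Now apply Proposition~\ref{prop:count} with $\sigma=0$.
\end{proof}

\section{Exceptional directions and small characteristic}\label{sec:exceptions}
We finish by showing that \eqref{eq:main} can fail when the hypotheses on $a$ or on $p$ are dropped. Take $f_0=cT^{kd}$ and $h=(k-s)d$, so that $m=sd$ and $M=1$.

Suppose that $\gamma\in\FF_q[u]^s$ has degree $e\ge1$ and satisfies
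\[
\gamma(0)=a,\qquad F(\gamma(u))\equiv c\pmod{u^\mu},\qquad\mu>se.
\]
Substitute for $u$ any polynomial in $t$ of degree at most $d/e$ that is divisible by $t^{\lfloor m/\mu\rfloor+1}$. The result is a curve counted by $R_a(f_0,h)$, and each curve arises at most $e$ times. Hence
\[
R_a(f_0,h)\ge e^{-1}q^{\lfloor d/e\rfloor-\lfloor sd/\mu\rfloor}.
\]
This contradicts \eqref{eq:main} for large $d$ as soon as $\epsilon<1/e-s/\mu$. In the examples below, $F=x_1^k+\dots+x_s^k$.

\subsection{First case: special directions}
If $s<k$, the line $\gamma=(1,u,0,\dots,0)$ has $\mu=k>s$. So $a=(1,0,\dots,0)$ is exceptional for small $\epsilon$, in every characteristic.

If $s=k=3$, then for each $b\in\FF_q$ the line $\gamma=(1,b+u,-b-u)$ lies on $F=1$. This gives $q$ exceptional directions, so the order of magnitude $q^{s-2}$ in Theorem~\ref{thm:main} is attained. Further exceptional directions come from the curve
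\[
\gamma=(9u^4,\ 3u-9u^4,\ 1-9u^3),
\]
with which Mahler \cite{Mahler} disproved Hypothesis~K for cubes over the integers.

\subsection{Second case: small characteristic}
Here we drop the assumption $p>k$. Let $2\le s<p$ and $k=p+1$, so that $F$ is still nonsingular. For any $a$ with $F(a)=c$, choose $w\in\FF_q^s\smallsetminus\{0\}$ with $\sum_ia_i^pw_i=0$. Then
\[
F(a+uw)=\sum_i(a_i+uw_i)(a_i^p+u^pw_i^p)\equiv c\pmod{u^p}.
\]
Thus, for $\epsilon<1-s/p$, the estimate \eqref{eq:main} fails for every $a$, over every finite field of characteristic $p$. The hypothesis that $p$ is large in Theorem~\ref{thm:main} therefore cannot be replaced by the hypothesis that $q$ is large.

\end{document}
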